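\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Dens}{\mathcal{G}}
\newcommand{\Ell}{\mathcal{E}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}
\title{A phase rule for singularities in optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal transport with quadratic cost onto a nonconvex Lipschitz target in $\R^n$. For a generic smooth target density, every subdifferential of the potential is a polytope with at most $n+1$ vertices, and the points with at least $k+1$ vertices form a set of Hausdorff dimension at most $n-k$. Hence generically there are no isolated singular points, whether or not the target has holes. If the boundary of the target contains no segment, generically the singular set has codimension one at each of its points. For all densities bounded above and below, we also determine the homotopy type of the closed singular set.
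\end{abstract}
\maketitle

\section{Main results}\label{sec: main}

Let $X\subset\R^n$, $n\geq 2$, be a bounded connected open set, the \emph{source}, and let $Y\subset\R^n$ be a bounded open set, the \emph{target}. They carry probability measures $\mu=f\,dx$ and $\nu=g\,dy$ with
\begin{align}\label{eqn: bounds}
\Lambda^{-1}\leq f\leq\Lambda\ \text{ on }X,\qquad \Lambda^{-1}\leq g\leq\Lambda\ \text{ on }Y.
\end{align}
The optimal transport problem with quadratic cost asks for a map $T$ with $T_\#\mu=\nu$ that minimizes $\int|x-T(x)|^2d\mu$. By \cite{Bre91} the minimizer is unique, and $T=\nabla u$ for a convex function $u$, the \emph{Brenier solution}.

When $Y$ is convex, $T$ is continuous in $X$, and it is smooth if the densities are \cite{Caf92}. For other targets $u$ can have \emph{singular points}, by which we mean points of $X$ where it is not differentiable. We write $\Sigma$ for the closure in $X$ of the set of singular points. This set is Lebesgue negligible under mild assumptions \cite{Fig10, FK10}. Kim and Kitagawa \cite{KK16} showed that it has no isolated points if the target has no holes, and they pointed out that its geometric structure was unknown above dimension two.

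One would like to know which singularities actually occur. The map splits a singular point $x$ among the extreme points of the subdifferential $\partial u(x)$, and these may form a continuum even for constant densities and analytic domains. The basic example is the transport of a ball onto a concentric shell, which sends the center to a whole sphere. Our main theorem says that such behavior is exceptional. Typical singularities obey the same count as coexisting phases in Gibbs' phase rule: each additional image costs one dimension.

Let $\Dens$ be the set of probability densities $g$ on $Y$ that are smooth, have bounded derivatives of every order, and satisfy $\inf g>0$. With the topology of uniform convergence of all derivatives, $\Dens$ is a Baire space. A property holds for \emph{generic} $g$ if it holds outside a countable union of nowhere dense subsets of $\Dens$. In particular it then holds on a dense set.

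\begin{thm}\label{thm: phase rule}
Assume that $Y$ has Lipschitz boundary, or that $X$ is convex. Let $f$ be the restriction to $X$ of a smooth positive function on $\R^n$. Then for generic $g\in\Dens$ the Brenier solution $u$ has the following properties.
\begin{enumerate}[(i)]
\item For every $x\in X$, the set $\partial u(x)$ is a polytope with at most $n+1$ vertices.
\item For $1\leq k\leq n$, the set of $x\in X$ for which $\partial u(x)$ has at least $k+1$ vertices has Hausdorff dimension at most $n-k$.
\end{enumerate}
\end{thm}

The two domains and the source density are fixed here, and for a convex source the target is an arbitrary bounded open set. As a consequence, generic singularities are never isolated, and for curved targets they are accompanied by \emph{tears}. These are Lipschitz hypersurfaces across which $T$ jumps (Definition~\ref{def: tear}).

\begin{cor}\label{cor: tears}
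Let $Y$ have Lipschitz boundary, and let $f$ and the generic density $g$ be as in Theorem~\ref{thm: phase rule}. Then $u$ has no isolated singular point.

Suppose also that $n=2$, or that $\partial Y$ contains no line segment (for instance, $\partial Y$ is real analytic). Then $\Sigma$ is the closure in $X$ of the union of the tears of $T$, and at every singular point $x_0$,
\begin{align*}
\liminf_{r\to0}\ r^{1-n}\,\Haus^{n-1}\big(\Sigma\cap B_r(x_0)\big)>0.
\end{align*}
\end{cor}

So in the second case a generic optimal map is either smooth in $X$ or torn along a hypersurface. Our other theorem needs no genericity, and describes how holes are reflected in the singular set. For Lipschitz $Y$, a \emph{hole} is a bounded connected component of $\R^n\setminus Y$.

\begin{thm}\label{thm: topology}
Let $Y$ have Lipschitz boundary, and let $f$, $g$ be measurable and satisfy \eqref{eqn: bounds}.
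\begin{enumerate}[(i)]
\item $\Sigma=\{x\in X\mid \partial u(x)\cap Y=\emptyset\}$, and $\Sigma$ is the support in $X$ of the measure $A\mapsto|\partial u(A)\setminus Y|$. The map $T$ is a homeomorphism from $X\setminus\Sigma$ onto an open subset of $Y$, and a smooth diffeomorphism if $f$ and $g$ are smooth.
\item $\Sigma$ is a retract of an open subset of $\R^n$, hence locally contractible, and it is homotopy equivalent to $\partial u(X)\setminus Y$. If $\Sigma_0$ is a compact component of $\Sigma$, then $\partial u(\Sigma_0)$ is a hole with the homotopy type of $\Sigma_0$.
\item If $X$ is convex, then every hole arises in this way from exactly one compact component, and $\Sigma\cup\partial X$ is homotopy equivalent to $\R^n\setminus Y$.
\end{enumerate}
\end{thm}

In particular, if $Y$ has no holes, every singular point is joined within $\Sigma$ to points arbitrarily close to $\partial X$.

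\begin{rmk}
Genericity cannot be dropped from Theorem~\ref{thm: phase rule} or Corollary~\ref{cor: tears}. For $2\leq j\leq n$ write $x=(x',x'')\in\R^j\times\R^{n-j}$, and let $u=\varphi(|x'|)+|x''|^2/2$ with $\varphi'(r)=(1+r^j)^{1/j}$. Then $\nabla u$ preserves volume and maps a product of unit balls onto a Lipschitz domain. The singular set $\{x'=0\}$ has codimension $j$, and the subdifferentials along it are $j$-dimensional balls.

The bounds in Theorem~\ref{thm: phase rule} are attained on an open set of densities. Let $X$ be the unit ball with $f$ constant, and let $Y$ consist of $n+1$ small equal balls around the vertices of a regular simplex centered at $0$. Then $u=\max(u_0,\dots,u_n)$, where $\nabla u_i$ takes values in the closure of the $i$-th ball. The map $(u_1-u_0,\dots,u_n-u_0)$ is a small Lipschitz perturbation of a linear isomorphism. It vanishes at $0$ when $g$ is constant, and so vanishes somewhere in $X$ for all nearby $g$. Hence $u_0=\dots=u_k=u$ on a subset of $X$ of dimension $n-k$.
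\end{rmk}

\begin{rmk}
For any convex function, the set where $\dim\partial u(x)\geq k$ has dimension at most $n-k$ \cite{Zaj79}. This does not restrict the number of extreme points, which is the subject of Theorem~\ref{thm: phase rule}. Singular sets of planar optimal maps were studied in \cite{Yu07, Fig10}, and for polygonal targets in \cite{CLL23}. In higher dimensions, Kitagawa and McCann \cite{KM19} constructed tears and their intersections when the target is given as a union of separated pieces, and Chen and Liu \cite{CL22} proved regularity of the tear for two convex pieces. Chen, Li, Li, Liu and Wu \cite{CLLLW26} recently obtained the upper bound $n-1$ for the dimension of the closed singular set. Corollary~\ref{cor: tears} gives the matching lower bound for generic densities. Examples with special singular structure are built in \cite{Moo21, RS26}. We know of no earlier generic result on the singularities of optimal maps. The models for ours are the theorems on generic central sets \cite{Yom81, Mat83} and the finiteness theorem of Bernard and Contreras \cite{BC08} for minimizing measures.

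McCann and Rakshit \cite{MR26} proved that $\Sigma$ agrees with the support of the excess Monge--Amp\`ere measure when $n=2$, and up to an $\Haus^{n-1}$-null set in general. They showed that exact equality can fail for $n\geq3$, and that separated cavities of a planar target produce disjoint parts of $\Sigma$. By Theorem~\ref{thm: topology}, both the equality and the separation of holes hold in every dimension once the target is Lipschitz. The analogous homotopy theorems for medial axes and Hamilton--Jacobi equations are in \cite{Lie04, CCF21}; see \cite{Mar22} for semicouplings.

The theorem of \cite{KK16} covers all costs satisfying the weak Ma--Trudinger--Wang condition, while we treat only the quadratic cost. We also make no claim that generic tears are smooth.
\end{rmk}

The obstacle to a transversality argument is that the extreme points of $\partial u(x)$ lie on $\partial Y$, where no second derivative estimates are available, so we cannot linearize. Instead we choose the perturbed density by solving a penalized problem, in which the density depends on the potential. An Alexandrov--Bakelman--Pucci argument then shows that the dual potential can be raised or lowered almost independently near finitely many exposed points (Proposition~\ref{prop: response}). The coarea formula does the rest.

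Throughout, $|A|$ is Lebesgue measure, and $\ol A$, $\inte A$, $\conv A$ are the closure, interior and convex hull of $A$.

\section{Relevant definitions and preliminaries}\label{sec: prelim}

We collect standard facts on Brenier solutions and the Monge--Amp\`ere equation; see \cite{Fig17, Vil03}. Put $D:=\conv\ol X$, and fix a closed ball $D^*$ with $\ol Y\subset\inte D^*$.

\begin{defin}\label{def: gap}
A \emph{Brenier solution} is the restriction $u$ to $X$ of a convex function on $\R^n$ whose gradient pushes $\mu$ forward to $\nu$. Its \emph{dual} is
\begin{align*}
v(y):=\sup_{x\in X}\big(x\cdot y-u(x)\big),\qquad y\in\R^n.
\end{align*}
We extend $u$ to $\R^n$ by $u(x):=\max_{y\in D^*}(x\cdot y-v(y))$, and define the \emph{gap}
\begin{align*}
G(x,y):=u(x)+v(y)-x\cdot y\geq0,\qquad (x,y)\in D\times D^*.
\end{align*}
\end{defin}

For $x\in X$, the set $\partial u(x)$ is the convex hull of limits of $\nabla u$ along any set of full measure. Therefore
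\begin{align}\label{eqn: extreme}
\text{every extreme point of $\partial u(x)$ lies in $\ol Y$}\qquad(x\in X).
\end{align}
In particular the extension does not change $u$ on $X$. For $x\in X$ and $y\in\inte D^*$,
\begin{align*}
\partial u(x)=\{y'\in D^*\mid G(x,y')=0\},\qquad \partial v(y)=\{x'\in D\mid G(x',y)=0\}.
\end{align*}
The optimal plan $(\mathrm{id},T)_\#\mu$ is concentrated on $\{G=0\}$. Hence $\mu(\partial v(E))=\nu(E)$ for Borel sets $E$, and by \cite{McC97}, with $D^2v$ the pointwise Hessian,
\begin{align}\label{eqn: MA}
\det D^2v=g/f(\nabla v)\qquad\text{a.e. in }Y.
\end{align}
Since $X$ is connected, $u$ is unique up to a constant, so $G$ is unique. By the Arzel\`a--Ascoli theorem, uniform convergence of target densities implies uniform convergence of the gaps. We will often use the identity
\begin{align}\label{eqn: four point}
G(x',y')-G(x,y')=G(x',y)-G(x,y)-(y'-y)\cdot(x'-x).
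\end{align}

For a convex function $w$, the \emph{Monge--Amp\`ere measure} is $E\mapsto|\partial w(E)|$. Its absolutely continuous part has density $\det D^2w$, and it does not decrease when a convex function is added to $w$. We use Caffarelli's interior theory in the following form.

\begin{thm}[\cite{Caf90, Caf91}, see {\cite[Chapter 4]{Fig17}}]\label{thm: Caffarelli}
Let $w$ be a convex function that is strictly convex in an open set $O$. Suppose that its Monge--Amp\`ere measure in $O$ is $F(y,w,\nabla w)\,dy$, with $F$ smooth and positive. Then $w\in C^\infty(O)$. If $w_j$ are such functions for data $F_j$, and if $w_j\to w$ locally uniformly and $F_j\to F$ in $C^\infty_{\mathrm{loc}}$, then $w_j\to w$ in $C^\infty_{\mathrm{loc}}(O)$.
\end{thm}

The second assertion holds because the interior estimates depend on the solution only through its Lipschitz constant and its modulus of strict convexity.

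An \emph{ENR} is a space homeomorphic to a retract of an open subset of a Euclidean space. Topological manifolds with boundary are ENRs, and an ENR in $\R^n$ is a retract of one of its open neighborhoods. The next result is a special case of the Vietoris--Smale theorem.

\begin{thm}[\cite{Sma57, Lac69}]\label{thm: Smale}
A proper continuous surjection between ENRs whose fibers are homeomorphic to compact convex sets is a homotopy equivalence.
\end{thm}

\begin{defin}\label{def: cone}
An open set $Y$ has the \emph{cone property} at $y\in\ol Y$ if there are $r>0$ and a nonempty open set $E\subset\R^n$ such that $(Y\cap B_r(y))+te\subset Y$ for all $e\in E$ and $0\leq t\leq r$.
\end{defin}

This holds at every point of $Y$. It holds at every point of $\ol Y$ if $Y$ is Lipschitz, and in particular if $Y$ is convex.

\begin{defin}\label{def: tear}
A \emph{tear} of $T$ is a subset of $X$ that, in some orthonormal coordinates, is the graph $\{x_n=\tau(x')\}$ over an open $(n-1)$-ball of a difference $\tau$ of two Lipschitz convex functions, and across which $\partial u/\partial x_n$ jumps by at least a fixed positive amount.
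\end{defin}

\section{Proof of Theorem~\ref{thm: phase rule}}\label{sec: phase}

We need to know that $v$ solves the Monge--Amp\`ere equation in the sense of Alexandrov on both sides of $\partial Y$. This follows from the strict convexity statement below, which uses only \eqref{eqn: bounds}. Statements of this type go back to Caffarelli \cite{Caf92, Caf92b} for convex domains; see \cite{FK10} for interior points and \cite{AC16} for convex holes. Here translations along a cone take the place of convexity.

\begin{prop}\label{prop: strict}
Let $x_0\in D$, and suppose that for some $\delta>0$ almost every point of $D\cap B_\delta(x_0)$ lies in $X$. Suppose that $Y$ has the cone property at every $y\in\ol Y$ with $G(x_0,y)=0$. If $y_0\in D^*$ and $G(x_0,y_0)=0$, then $x_0$ is the only zero of $G(\cdot,y_0)$ in $D$.

The same holds with the roles of $(X,D)$ and $(Y,D^*)$ exchanged.
\end{prop}

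\begin{proof}
The argument is symmetric in the two variables, so we prove the first statement. For $y\in D^*$ let $S_h(y):=\{x\in D\mid G(x,y)\leq h\}$, a compact convex set. Suppose that $S_0(y_0)\neq\{x_0\}$. After changing $y_0$, we may assume that $K:=S_0(y_0)$ has the largest dimension among the sets $S_0(y)$ containing $x_0$. Then
\begin{align}\label{eqn: maximal}
K\subset S_0(y)\quad\Longrightarrow\quad S_0(y)=K.
\end{align}
Indeed, the two sets have the same affine hull, and the affine function $G(\cdot,y)-G(\cdot,y_0)$ vanishes on it. Fix $x_1\in K\setminus\{x_0\}$. Below, $c$ and $C$ are positive constants independent of $h$ and of the integer $N$ introduced in Step 3.

\emph{Step 1: a section of almost maximal volume.} Let
\begin{align*}
V(h):=\sup\{|S_h(y)|\mid y\in D^*,\ K\subset S_h(y)\}.
\end{align*}
Since $G$ is Lipschitz, $V(h)\geq|S_h(y_0)|\geq ch^n$ for small $h$. Put $\theta:=\min\{1,\delta/(2\diam D)\}$ and $M:=1+4n/\theta$. There are arbitrarily small $h$ with
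\begin{align}\label{eqn: doubling}
V(3Mh)\leq2(3M)^nV(h),
\end{align}
since otherwise iteration would contradict $V(h)\geq ch^n$. For each such $h$ choose $S=S_h(y)\supset K$ with $|S|\geq V(h)/2$.

By John's lemma there is an ellipsoid $\Ell$ centered at $0$ with $b+\Ell\subset S\subset b+n\Ell$. Put $\|p\|:=\max_{z\in\Ell}p\cdot z$. With $b':=x_0+\theta(b-x_0)$ we have $b'+\theta\Ell\subset S\cap B_\delta(x_0)$. Let $A_0$ be the set of $p\in Y$ such that $G(x,p)=0$ for some $x\in b'+\frac\theta2\Ell$. Then
\begin{align*}
\nu(A_0)\geq\mu\big(b'+\tfrac\theta2\Ell\big)\geq c|S|.
\end{align*}
For such a pair $(x,p)$ and any $x'\in S$, identity \eqref{eqn: four point} gives
\begin{align*}
0\leq G(x',p)\leq h-(p-y)\cdot(x'-x).
\end{align*}
Taking $x'\in x+\frac\theta2\Ell$ shows that $\|p-y\|\leq2h/\theta$. Taking any $x'\in S$ then shows that $S\subset S_{Mh}(p)$. By \eqref{eqn: doubling}, $|S_{3Mh}(p)|\leq C|S|$. A convex set that contains $b+\Ell$ and has comparable volume lies in a bounded dilate of it. Thus
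\begin{align}\label{eqn: comparable}
K\subset S_{Mh}(p),\qquad S_{3Mh}(p)\subset b+C_1\Ell\qquad\text{for all }p\in A_0,
\end{align}
with $C_1$ independent of $h$.

\emph{Step 2: localization.} Cover the compact set $\{y'\in\ol Y\mid G(x_0,y')=0\}$ by finitely many balls as in Definition~\ref{def: cone}. Since $G(x_0,\cdot)\leq Mh$ on $A_0$, these balls cover $A_0$ when $h$ is small. Also, $A_0$ is covered by a bounded number of sets of $\|\cdot\|$-diameter at most $h/(2C_1)$. So some Borel set $A\subset A_0$ with $|A|\geq c|S|$ lies in one of these sets and in one of the balls. Along a subsequence the ball does not depend on $h$, and we fix an associated vector $e$ with $e\cdot(x_1-x_0)\neq0$. Fix also $p\in A$. By \eqref{eqn: comparable},
\begin{align}\label{eqn: slab}
|(p'-p)\cdot(x-x')|\leq h\qquad\text{for }p'\in A\text{ and }x,x'\in S_{3Mh}(p).
\end{align}
The point $p$ depends on $h$. Any limit $p_\infty$ as $h\to0$ satisfies $K\subset S_0(p_\infty)$, so $S_0(p_\infty)=K$ by \eqref{eqn: maximal}. Hence
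\begin{align}\label{eqn: tight}
\sup_{x\in S_{3Mh}(p)}\dist(x,K)\to0\qquad\text{as }h\to0.
\end{align}

\emph{Step 3: translation.} Fix an integer $N$ and put $\kappa:=3/|e\cdot(x_1-x_0)|$. For small $h$ the sets $A+i\kappa he$, $1\leq i\leq N$, lie in $Y$. They are disjoint, by \eqref{eqn: slab} applied to $x_1$ and $x_0$. We claim that for small $h$,
\begin{align*}
S_0(q)\subset S_{3Mh}(p)\qquad\text{for every $q$ in these translates.}
\end{align*}
Let $x_e$ maximize $e\cdot x$ over $K$. If $x\in S_0(q)\setminus S_{3Mh}(p)$, there is a point $\bar x$ on the segment $[x_e,x]$ with $G(\bar x,p)=3Mh$. By convexity $G(\bar x,q)\leq G(x_e,q)$. Using \eqref{eqn: four point}, \eqref{eqn: slab} and \eqref{eqn: tight},
\begin{align*}
2Mh\leq G(\bar x,p)-G(x_e,p)\leq(q-p)\cdot(\bar x-x_e)\leq h+N\kappa h\,o(1).
\end{align*}
This is impossible for small $h$, and the claim follows.

All the mass of the $N$ translates therefore comes from $S_{3Mh}(p)$. This gives $cN|S|\leq\mu(S_{3Mh}(p))\leq C|S|$, a contradiction for large $N$.
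\end{proof}

From now on $Y$ is Lipschitz or $X$ is convex. We define
\begin{align*}
W:=\partial u(X)\ \text{ if $Y$ is Lipschitz},\qquad W:=\inte D^*\ \text{ otherwise}.
\end{align*}

\begin{cor}\label{cor: W}
\begin{enumerate}[(a)]
\item $W$ is open and contains $\partial u(X)$. A compact subset of $W$ is also contained in the corresponding set for any other density whose gap is uniformly close to $G$.
\item If $y\in W\cap Y$ and $G(x,y)=0$, then $y$ is the only zero of $G(x,\cdot)$ in $D^*$. In particular, $v$ is strictly convex in $W\cap Y$.
\item In $W$, the Monge--Amp\`ere measure of $v$ equals $\mathbf 1_Y\,g/f(\nabla v)\,dy$.
\item If $Y$ is Lipschitz, then $v\in C^1(W)$, and $\nabla v:W\to X$ is a proper surjection whose fiber over $x$ is $\partial u(x)$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Y$ be Lipschitz. By Proposition~\ref{prop: strict}, $\partial v(y)=\{x\}$ whenever $x\in X$ and $y\in\partial u(x)$. Hence
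\begin{align*}
W=\{y\in\inte D^*\mid G(\cdot,y)>0\text{ on the compact set }D\setminus X\}.
\end{align*}
This gives (a) and (d). In the other case (a) is trivial.

For (b), the zeros of $G(\cdot,y)$ lie in $X$ if $Y$ is Lipschitz, and $X$ is convex otherwise. In both cases $X$ has the cone property at these zeros, and the exchanged form of Proposition~\ref{prop: strict} applies at $y$.

For (c), let $E\subset W$ be Borel. In both cases $|\partial v(E)\setminus X|=0$, so $|\partial v(E)|\leq\Lambda\mu(\partial v(E))=\Lambda\nu(E)$. Now use \eqref{eqn: MA}.
\end{proof}

For the rest of this section $f$ is as in Theorem~\ref{thm: phase rule} and $g\in\Dens$. By Corollary~\ref{cor: W} and Theorem~\ref{thm: Caffarelli}, $v$ is smooth in $W\cap Y$. We record the points with many extreme subgradients by means of countably many configurations.

\begin{defin}\label{def: configuration}
A \emph{$k$-configuration} is a list $\alpha=(P_i,Q_i)_{i=0}^k$ of closed balls with rational centers and radii, such that $P_i\subset\inte Q_i$, each $P_i$ meets $\ol Y$, and the $Q_i$ are disjoint subsets of $\inte D^*$. A density $g\in\Dens$ is \emph{admissible} for $\alpha$ if for each $i$ we have $Q_i\subset W$, and there is $a_i\in X$ with
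\begin{align}\label{eqn: admissible}
32\max_{P_i}G(a_i,\cdot)<\min_{\partial Q_i}G(a_i,\cdot).
\end{align}
The \emph{coincidence set} is
\begin{align*}
E_\alpha(g):=\big\{x\in\ol X\bigm|\min_{P_i}G(x,\cdot)=0\text{ for }i=0,\dots,k\big\}.
\end{align*}
\end{defin}

The admissible densities form an open subset $\Dens_\alpha$ of $\Dens$. The set $E_\alpha(g)$ is compact, and any neighborhood of it contains $E_\alpha(g')$ for all $g'$ near $g$. Both facts follow from the continuous dependence of $G$ on $g$.

\begin{lem}\label{lem: exposed}
If $x\in X$ and $\partial u(x)$ has at least $k+1$ extreme points, then there is a $k$-configuration $\alpha$ with $g\in\Dens_\alpha$ and $x\in E_\alpha(g)$.
\end{lem}

\begin{proof}
By Straszewicz's theorem, $\partial u(x)$ has $k+1$ distinct exposed points $y_0,\dots,y_k$. They lie in $W\cap\ol Y$. Choose disjoint rational balls $Q_i\subset W$ with $y_i\in\inte Q_i$.

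Fix $i$, and let $\omega$ be such that $y_i$ is the only maximum point of $y\mapsto\omega\cdot y$ on $\partial u(x)$. Put $a:=x+t\omega$ for small $t>0$. The directional derivative of $u$ at $x$ along $\omega$ is $\omega\cdot y_i$, so $G(a,y_i)=o(t)$. By \eqref{eqn: four point},
\begin{align*}
G(a,y)\geq G(x,y)+t\,\omega\cdot(y_i-y).
\end{align*}
On a neighborhood of the compact set $\partial Q_i\cap\partial u(x)$, the function $\omega\cdot(y_i-y)$ has a positive lower bound. On the rest of $\partial Q_i$, the function $G(x,y)$ has one. Hence $G(a,\cdot)\geq ct$ on $\partial Q_i$ for small $t$. For such $t$, \eqref{eqn: admissible} holds with $a_i=a$ and any sufficiently small rational ball $P_i$ containing $y_i$.
\end{proof}

Fix a $k$-configuration $\alpha$ and $g\in\Dens_\alpha$, with potentials $u$, $v$. We now build a family of perturbations of $g$. Let $O:=Y\cap\bigcup_i\inte Q_i$. Take $K\geq1$ and a function $\chi\in C_c^\infty(O)$ with $0\leq\chi\leq1$ and $\chi\not\equiv0$; both are chosen later. For $s=(s_0,\dots,s_k)\in\R^{k+1}$ write $|s|:=\max_i|s_i|$, and let
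\begin{align*}
\phi_s:=v+s_i\qquad\text{on }Q_i.
\end{align*}
The next lemma produces a density whose dual potential is drawn towards $\phi_s$. A similar penalization approximates envelopes in complex geometry \cite{Ber19}.

\begin{lem}\label{lem: penalized}
For each $s$ there are a probability density $g_s$ on $Y$ and a Brenier solution $u_s$ from $\mu$ to $g_s\,dy$, with dual $v_s$, such that
\begin{align}\label{eqn: feedback}
g_s=g\,\Big(1+\frac\chi2\tanh\big(K(v_s-\phi_s)\big)\Big).
\end{align}
For $s=0$ these are $g$, $u$, $v$, and for all $s$, $s'$,
\begin{align}\label{eqn: contraction}
|u_s-u_{s'}|\leq|s-s'|,\qquad|v_s-v_{s'}|\leq|s-s'|.
\end{align}
For small $s$ we have $g_s\in\Dens$, and $g_s\to g$ in $\Dens$ as $s\to0$.
\end{lem}

\begin{proof}
For $w\in C(\ol Y)$ let $w^*(x):=\max_{\ol Y}(x\cdot y-w(y))$. Put $\beta(r):=(2K)^{-1}\log\cosh(Kr)$ and
\begin{align*}
J_s(w):=\int w^*d\mu+\int w\,d\nu+\int\chi\,\beta(w-\phi_s)\,d\nu.
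\end{align*}

\emph{Existence.} Replacing $w$ by $\sup_{x\in X}(x\cdot y-w^*(x))$ lowers $w$ and preserves $w^*$ on $X$. Since $|\beta'|\leq1/2$, it does not increase $J_s$. So there is an equi-Lipschitz minimizing sequence. The sum of the first two terms of $J_s$ is bounded below, and the third then bounds the sequence uniformly. Hence a minimizer $w$ exists.

For $\varphi\in C(\ol Y)$, the derivative of $(w+t\varphi)^*(x)$ at $t=0$ is $-\varphi(\nabla w^*(x))$ wherever $w^*$ is differentiable, as in \cite{Gan94}. The first variation of $J_s$ therefore gives
\begin{align*}
(\nabla w^*)_\#\mu=\big(1+\chi\,\beta'(w-\phi_s)\big)\,\nu=:g_s\,dy,\qquad g/2\leq g_s\leq3g/2.
\end{align*}
So $u_s:=w^*|_X$ is a Brenier solution. Its dual $v_s$ agrees with $w$ at the values of $\nabla w^*$ on $X$. These are dense in $\ol Y$, so $v_s=w$ on $\ol Y$. This proves \eqref{eqn: feedback}.

\emph{Uniqueness.} The functional $J_s$ is convex and $\beta$ is strictly convex, so two minimizers agree on $\{\chi>0\}$. They then define the same $g_s$. Hence they differ by a constant, which must be zero. For $s=0$ the minimizer is $v$, because $v$ minimizes the sum of the first two terms and makes the third vanish.

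\emph{Comparison.} Suppose $s_i\leq s_i'$ for all $i$, and let $w$, $w'$ be the minimizers. Write $\wedge$ and $\vee$ for minimum and maximum. Then $(w\wedge w')^*=w^*\vee w'^*$ and $(w\vee w')^*\leq w^*\wedge w'^*$. By convexity of $\beta$,
\begin{align*}
\beta(w\wedge w'-\phi_s)+\beta(w\vee w'-\phi_{s'})\leq\beta(w-\phi_s)+\beta(w'-\phi_{s'}).
\end{align*}
Thus $J_s(w\wedge w')+J_{s'}(w\vee w')\leq J_s(w)+J_{s'}(w')$. So $w\wedge w'$ minimizes $J_s$, and $w\leq w'$ by uniqueness. Adding one constant to all the $s_i$ adds that constant to the minimizer. Hence $|w-w'|\leq|s-s'|$ on $\ol Y$ for arbitrary $s$, $s'$. The bound passes to $u_s$ on $X$, and then to $v_s$ and $u_s$ on $\R^n$ by Definition~\ref{def: gap}.

\emph{Smoothness.} By \eqref{eqn: contraction} the gaps $G_s$ converge uniformly to $G$ as $s\to0$. So for small $s$, Corollary~\ref{cor: W} applies to $v_s$ on each $Q_i$. In $O$, the function $v_s$ is strictly convex and has Monge--Amp\`ere measure $g_s/f(\nabla v_s)\,dy$. By \eqref{eqn: feedback}, this density is a smooth positive function of $(y,v_s,\nabla v_s)$ that depends smoothly on $s$. Theorem~\ref{thm: Caffarelli} gives $v_s\to v$ in $C^\infty_{\mathrm{loc}}(O)$. Since $\chi$ has compact support in $O$, we get $g_s\to g$ in $\Dens$.
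\end{proof}

The penalty acts only on a compact subset of $Y$. The following estimate shows that it nevertheless controls $v_s$ on all of $P_i$, including on $\partial Y$ and outside $Y$.

\begin{prop}\label{prop: response}
One can choose $K$, $\chi$ and $\rho>0$ so that for $|s|,|s'|<\rho$ and $0\leq i\leq k$,
\begin{align*}
\big|v_s-v_{s'}-(s_i-s_i')\big|\leq\tfrac14|s-s'|\qquad\text{on }P_i.
\end{align*}
\end{prop}

\begin{proof}
Fix $i$ and drop it from $P_i$, $Q_i$, $a_i$. By \eqref{eqn: admissible} and \eqref{eqn: contraction}, there is $h>0$ such that for small $s'$,
\begin{align}\label{eqn: barrier}
G_{s'}(a,\cdot)<h/32\ \text{ on }P,\qquad G_{s'}(a,\cdot)>h\ \text{ on }\partial Q.
\end{align}
We take $\rho\leq1/K$ so small that \eqref{eqn: barrier} holds and Corollary~\ref{cor: W} applies on $Q$ for all parameters of norm less than $\rho$. The constants $c$, $C$ below depend on $n$, $f$, $g$, $D$, $Q$ and $h$, but not on $K$, $\chi$, $s$ or $s'$.

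Put $\eps:=|s-s'|>0$ and $\psi:=v_s-v_{s'}-(s_i-s_i')$. By \eqref{eqn: contraction}, $|\psi|\leq2\eps$. Since $s$ and $s'$ can be exchanged, it suffices to rule out $\psi(y_0)>\eps/4$ at a point $y_0\in P$. Suppose this happens, and set
\begin{align*}
\lambda:=2\eps/h,\qquad\omega:=\lambda\,G_{s'}(a,\cdot)+\eps/8-\psi.
\end{align*}
By \eqref{eqn: barrier}, $\omega>0$ on $\partial Q$ and $\omega(y_0)<-\eps/16$.

Let $r:=\eps/(16\diam Q)$. Let $\Con$ be the compact set of points at which $\omega(y)-p\cdot y$ attains its minimum over $Q$ for some $|p|\leq r$. On $\Con$ we have $\omega<0$. Therefore
\begin{align}\label{eqn: contact}
\Con\subset\inte Q,\qquad\psi>\eps/8\ \text{ on }\Con.
\end{align}
The convex function
\begin{align*}
\Gamma(y):=\max_{|p|\leq r}\Big(p\cdot y+\min_{z\in Q}\big(\omega(z)-p\cdot z\big)\Big)
\end{align*}
is $r$-Lipschitz. It satisfies $\Gamma\leq\omega$ on $Q$ with equality on $\Con$, and $B_r(0)\subset\partial\Gamma(\Con)$. By the definition of $\omega$, there is a constant $b$ such that
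\begin{align}\label{eqn: touching}
v_s+\Gamma\leq(1+\lambda)v_{s'}-\lambda\,a\cdot y+b\quad\text{on }Q,\qquad\text{with equality on }\Con.
\end{align}
At a point of $\Con$, a subgradient of the left side is thus a subgradient of the right side. So for Borel sets $E\subset\Con$,
\begin{align*}
|\partial\Gamma(E)|\leq|\partial(v_s+\Gamma)(E)|\leq(1+\lambda)^n|\partial v_{s'}(E)|.
\end{align*}
By Corollary~\ref{cor: W}(c), the Monge--Amp\`ere measure of $\Gamma$ on $\Con$ is absolutely continuous and carried by $Y$. Consequently
\begin{align}\label{eqn: ABP}
c\,\eps^n\leq|\partial\Gamma(\Con)|=\int_{\Con\cap Y}\det D^2\Gamma\,dy.
\end{align}

At almost every point of $\Con\cap Y$, the functions $v_s$, $v_{s'}$ and $\Gamma$ are twice differentiable, and \eqref{eqn: MA} holds for $v_s$ and $v_{s'}$. At such a point \eqref{eqn: touching} gives
\begin{align*}
|\nabla v_s-\nabla v_{s'}|\leq r+\lambda\diam D\leq C\eps,\qquad D^2v_s+D^2\Gamma\leq(1+\lambda)D^2v_{s'}.
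\end{align*}
The arguments of $\tanh$ in \eqref{eqn: feedback} for $s$ and $s'$ lie in $[-2,2]$, by \eqref{eqn: contraction} and $\rho\leq1/K$. Their difference is $K\psi$. So \eqref{eqn: contact} yields
\begin{align*}
g_s-g_{s'}\geq cK\chi\,\eps.
\end{align*}
Recall that $f$ is Lipschitz and positive on $D$, and that $g_s$, $g_{s'}$ lie between $g/2$ and $3g/2$. Minkowski's determinant inequality now gives
\begin{align*}
0\leq(\det D^2\Gamma)^{1/n}\leq(1+\lambda)\Big(\frac{g_{s'}}{f(\nabla v_{s'})}\Big)^{1/n}-\Big(\frac{g_s}{f(\nabla v_s)}\Big)^{1/n}\leq(C-cK\chi)\,\eps.
\end{align*}
Choose $K>C/c$. Then $\chi<1$ almost everywhere on $\Con\cap Y$, and \eqref{eqn: ABP} implies
\begin{align*}
c\,\eps^n\leq C\eps^n\,\big|\{y\in O\mid\chi(y)<1\}\big|.
\end{align*}
This is false if $\chi=1$ outside a subset of $O$ of sufficiently small measure. The choices of $K$ and $\chi$ can be made for all $i$ at once, and $\rho$ is chosen last.
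\end{proof}

We can now prove the main theorem.

\begin{proof}[\bf Proof of Theorem~\ref{thm: phase rule}]
Let $1\leq k\leq n+1$, let $\alpha$ be a $k$-configuration, and let $g\in\Dens_\alpha$. Take the family $g_s$ from Proposition~\ref{prop: response}, restricted to $s_0=0$ and $|s|<\rho$. We regard $s$ as a point of $\R^k$.

Let $x\in E_\alpha(g_s)$ and $x'\in E_\alpha(g_{s'})$. For every $i$,
\begin{align*}
u_s(x)=\max_{y\in P_i}\big(x\cdot y-v_s(y)\big),\qquad u_{s'}(x')=\max_{y\in P_i}\big(x'\cdot y-v_{s'}(y)\big).
\end{align*}
With $R:=\max_{D^*}|y|$, Proposition~\ref{prop: response} gives
\begin{align*}
\big|u_s(x)-u_{s'}(x')+s_i-s_i'\big|\leq\tfrac14|s-s'|+R|x-x'|.
\end{align*}
Combining this with the same inequality for $i=0$ eliminates $u_s(x)-u_{s'}(x')$, and leaves
\begin{align*}
|s-s'|\leq4R\,|x-x'|.
\end{align*}
So the sets $E_\alpha(g_s)$ are disjoint, and the map that equals $s$ on $E_\alpha(g_s)$ is Lipschitz. Extend it to a Lipschitz map $\sigma:\R^n\to\R^k$. Then $E_\alpha(g_s)\subset\ol X\cap\sigma^{-1}(s)$.

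If $k=n+1$, the image of $\sigma$ is a null set, so $E_\alpha(g_s)=\emptyset$ for almost every $s$. If $k\leq n$, the coarea formula gives $\Haus^{n-k}(E_\alpha(g_s))<\infty$ for almost every $s$. In both cases such $s$ can be taken arbitrarily small, and $g_s\to g$ in $\Dens$.

For an integer $l\geq1$, let $\mathcal U_{\alpha,l}$ be the set of $g\in\Dens_\alpha$ such that
\begin{itemize}
\item if $k=n+1$: $E_\alpha(g)=\emptyset$;
\item if $k\leq n$: $E_\alpha(g)$ can be covered by open balls whose radii satisfy $\sum_jr_j^{\,n-k+1/l}<1/l$.
\end{itemize}
This set is open, by the remark after Definition~\ref{def: configuration}. We have just shown that it is dense in the open set $\Dens_\alpha$. Hence $\Dens_\alpha\setminus\mathcal U_{\alpha,l}$ is nowhere dense in $\Dens$.

Let $g$ lie outside these countably many sets, and let $\alpha$ be a $k$-configuration for which $g$ is admissible. Then $E_\alpha(g)$ is empty if $k=n+1$, and has Hausdorff dimension at most $n-k$ if $k\leq n$. By Lemma~\ref{lem: exposed}, these countably many sets $E_\alpha(g)$ cover all points of $X$ where $\partial u$ has at least $k+1$ extreme points. This proves (i) and (ii).
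\end{proof}

\section{Proofs of Theorem~\ref{thm: topology} and Corollary~\ref{cor: tears}}\label{sec: topology}

In this section $Y$ is Lipschitz, so $W=\partial u(X)$ and $\R^n\setminus Y$ is a topological manifold with boundary. We start with a topological lemma.

\begin{lem}\label{lem: collapse}
Let $W'$ and $X'$ be ENRs, and let $P:W'\to X'$ be a proper continuous surjection whose fibers are compact convex sets. Let $Z\subset W'$ be a closed subset that is an ENR and a union of fibers. Suppose that every fiber outside $Z$ is a single point. Then $P(Z)$ is an ENR, and $P:Z\to P(Z)$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $\varrho:N\to Z$ be a retraction of an open neighborhood of $Z$ in $W'$. The map $P$ is closed, so $N':=\{x\mid P^{-1}(x)\subset N\}$ is an open neighborhood of $P(Z)$ in $X'$, and $P:P^{-1}(N')\to N'$ is a quotient map. The map $P\circ\varrho$ is constant on each fiber over $N'$: such a fiber is either a single point or is fixed by $\varrho$. So $P\circ\varrho$ descends to a continuous retraction $N'\to P(Z)$. Hence $P(Z)$ is an ENR, and Theorem~\ref{thm: Smale} applies.
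\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm: topology}]
(i) Let $X_0:=\{x\in X\mid\partial u(x)\cap Y\neq\emptyset\}$. By Corollary~\ref{cor: W}(b), $\partial u(x)$ is a single point of $Y$ for each $x\in X_0$; this fact is due to Figalli and Kim \cite{FK10}. By upper semicontinuity of $\partial u$, the set $X_0$ is open. So $X_0$ meets neither $\Sigma$ nor the support of the measure in (i).

Let $x\in X\setminus X_0$, and let $B\subset X$ be an open ball around $x$. By Corollary~\ref{cor: W}(d), $\partial u(B)=(\nabla v)^{-1}(B)$ is open. It contains a point outside $Y$. Since $Y$ is Lipschitz, $\partial u(B)\setminus\ol Y$ is a nonempty open set. Thus $x$ lies in the support of the measure. By \eqref{eqn: extreme}, $B$ also contains a singular point, so $x\in\Sigma$.

We conclude that $X\setminus\Sigma=X_0$. The maps $T:X_0\to W\cap Y$ and $\nabla v:W\cap Y\to X_0$ are continuous and inverse to each other. For smooth densities, Theorem~\ref{thm: Caffarelli} and \eqref{eqn: MA} show that $\nabla v$ is a smooth diffeomorphism there.

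(ii) Apply Lemma~\ref{lem: collapse} to $\nabla v:W\to X$ and $Z=W\setminus Y$, which is an open subset of $\R^n\setminus Y$. By (i), $\nabla v(Z)=\Sigma$. So $\Sigma$ is an ENR and $\nabla v:Z\to\Sigma$ is a homotopy equivalence. The preimage $\partial u(\Sigma_0)$ of a component $\Sigma_0$ of $\Sigma$ is a component of $Z$ with the same homotopy type, and it is open in $\R^n\setminus Y$. If $\Sigma_0$ is compact, so is its preimage, which is then a hole.

(iii) If $X$ is convex, then $D=\ol X$ and Proposition~\ref{prop: strict} applies at every point of $D$. So for each $y\in D^*$ the function $G(\cdot,y)$ has exactly one zero $P(y)\in\ol X$. The map $P:D^*\to\ol X$ is continuous and onto, has compact convex fibers, and extends $\nabla v|_W$.

Let $x\in\partial X$, and let $e$ be an outer normal to $X$ at $x$. Then $v(y+te)\leq v(y)+t\,x\cdot e$ for $t\geq0$. So the fiber over $x$ contains, with each point $y$, the segment from $y$ to $\partial D^*$ in the direction $e$. By the exchanged form of Proposition~\ref{prop: strict}, a fiber that meets $Y$ is a single point. Hence the fibers over $\partial X$ miss $Y$, and $D^*\setminus Y=P^{-1}(\Sigma\cup\partial X)$. By Lemma~\ref{lem: collapse}, $\Sigma\cup\partial X$ is homotopy equivalent to $D^*\setminus Y$, which is a deformation retract of $\R^n\setminus Y$.

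Finally, the fibers over $\partial X$ are connected, miss $Y$, and reach $\partial D^*$, so they meet no hole. Every hole is therefore a compact component of $W\setminus Y$, and by (ii) it is the preimage of exactly one compact component of $\Sigma$.
\end{proof}

For the corollary we need to exclude flat facets on the boundary of the target. In the plane, compare \cite[Lemma 6.1]{MR23}.

\begin{lem}\label{lem: facet}
For $x\in X$, the set $\partial u(x)\cap\partial Y$ contains no $(n-1)$-dimensional disc.
\end{lem}

\begin{proof}
Suppose it does. Since $\partial Y$ is a Lipschitz hypersurface, it coincides with the disc near the center of the disc. So we may choose coordinates and $r>0$ such that $\{|y'|\leq2r,\ y_n=0\}\subset\partial u(x)$, and such that for small $t$ the set $\{|y'|\leq2r,\ 0<y_n\leq t\}$ lies in $W\cap Y$.

The convex function $G(x,\cdot)$ is $C^1$ in $W$, and it vanishes on the disc together with its gradient. Thus $0\leq G(x,\cdot)\leq o(t)$ on the set above. By convexity, its first $n-1$ partial derivatives are $o(t)$ on $A_t:=\{|y'|\leq r,\ 0<y_n\leq t\}$, and the last one is bounded. Hence $|\partial v(A_t)|=o(t^{n-1})$. But $|\partial v(A_t)|\geq ct$ by Corollary~\ref{cor: W}(c), which is a contradiction because $n\geq2$.
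\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor: tears}]
Let $x_0$ be a singular point. By Theorem~\ref{thm: phase rule}, $F:=\partial u(x_0)$ is a polytope with at least two vertices. By Theorem~\ref{thm: topology}(i), $F\cap Y=\emptyset$.

If $x_0$ is isolated, then $\{x_0\}$ is a compact component of $\Sigma$, so $F$ is a hole. As $Y$ is Lipschitz, $F$ has nonempty interior, and its facets lie in $\partial Y$. This contradicts Lemma~\ref{lem: facet}.

Now assume that $n=2$ or that $\partial Y$ contains no segment, and let $I$ be an edge of $F$ (possibly $I=F$). Then $I\not\subset\partial Y$, by hypothesis or by Lemma~\ref{lem: facet}. So $I$ contains a point $\bar y$ with $2\delta:=\dist(\bar y,\ol Y)>0$. Choose coordinates in which $e_n$ is parallel to $I$. The endpoints $y^\pm$ of $I$ lie in $\ol Y$, and we label them so that $\pm(y_n^\pm-\bar y_n)\geq2\delta$.

Choose a vector $\omega\perp e_n$ such that $I$ is the set of maximum points of $y\mapsto\omega\cdot y$ on $F$. For small $\eta>0$ consider the cylinder
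\begin{align*}
H:=\{\omega+(\xi',\xi_n)\mid|\xi'|\leq\eta,\ |\xi_n|\leq\eta\}.
\end{align*}
Since $F$ is a polytope, for $\zeta\in H$ the maximum points of $y\mapsto\zeta\cdot y$ on $F$ all lie in $I$. The only one is $y^+$ if $\zeta$ is in the top of $H$, and $y^-$ if $\zeta$ is in the bottom.

Suppose $t_j\downarrow0$, $\zeta_j\to\zeta$ in $H$, and $y_j\in\partial u(x_0+t_j\zeta_j)$. Any limit of $y_j$ lies in $F$, and by monotonicity of $\partial u$ it maximizes $y\mapsto\zeta\cdot y$ on $F$. Therefore, for all small $t$, every $x\in x_0+tH$ and $y\in\partial u(x)\cap\ol Y$ satisfy
\begin{align*}
|y_n-\bar y_n|>\delta.
\end{align*}
Moreover $y_n-\bar y_n$ is positive when $x$ is in the top of $x_0+tH$ and negative when $x$ is in the bottom.

By \eqref{eqn: extreme}, the one-sided derivatives of $u$ along $e_n$ are among these values $y_n$. So on each vertical segment of $x_0+tH$, the monotone function $\partial u/\partial x_n$ jumps across $[\bar y_n-\delta,\bar y_n+\delta]$ at exactly one point $(x',\tau(x'))$. For $b=\bar y_n\pm\delta$,
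\begin{align*}
u(x',\tau(x'))-b\,\tau(x')=\min_{x_n}\big(u(x',x_n)-b\,x_n\big)
\end{align*}
is a Lipschitz convex function of $x'$. The difference of these two functions is $2\delta\tau$. Hence the graph of $\tau$ is a tear. It lies within distance $Ct$ of $x_0$ and has $\Haus^{n-1}$-measure at least $ct^{n-1}$.

This holds for all small $t$, which gives the lower density bound. Tears consist of singular points, and singular points are dense in $\Sigma$. So $\Sigma$ is the closure in $X$ of the union of the tears.
\end{proof}

\end{document}
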